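\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}

\title{A sharp threshold for linear programs over popular matchings,\\ and strongly exponential monotone lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Popular matchings relax stable matchings by replacing the veto of a blocking pair with a majority vote. Faenza, Powers, and Zhang showed that optimizing over them is hard. Unless P=NP, one cannot handle forced or forbidden edges, approximate the minimum weight within any factor, or approximate the maximum weight better than the factor $1/2$, which is attainable.

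We prove these three statements unconditionally for linear programming, with optimal size bounds. On graphs with $m$ edges, an LP of size $O(m)$ attains the factor $1/2$. Every factor above $1/2$, however close, needs size $2^{\Omega(m)}$ in the worst case, and so do the other two tasks. The main tool is a lifting theorem with constant-size gadgets and no error term. It also gives an explicit monotone function in P on $n$ variables that needs monotone linear programs of size $2^{\Omega(n)}$, and hence monotone circuits of size $2^{\Omega(n)}$. To our knowledge, no superpolynomial bound was known in the first model, and no strongly exponential bound in the second.
\end{abstract}

\section{Introduction}

Much of the algorithmic theory of matchings is a theory of linear programs. The stable matchings of Gale and Shapley~\cite{GS} are a good example. Their convex hull has a description of linear size~\cite{Rot}, and this one LP handles weights, forced edges, and forbidden edges alike.

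Stability is demanding, since a single pair of agents can veto a matching. G\"ardenfors~\cite{Gar} proposed to ask only that the matching not lose an election against any other matching. Such matchings are called \emph{popular}. They include the stable matchings and a class of maximum size popular matchings called \emph{dominant}, and both classes have small LPs~\cite{CK,FK}. Faenza, Powers, and Zhang~\cite{FPZ} (see also~\cite{FKPZ}) proved that this tractability does not extend to all popular matchings. With forced or forbidden edges, feasibility is NP-complete. The minimum weight is inapproximable. For the maximum weight, taking the best stable or dominant matching gives a factor $1/2$, and any improvement is NP-hard.

These results leave open what an LP can do. They assume P$\neq$NP, and they do not apply to a formulation that is tailored to the preference lists and may be expensive to find. Faenza and Kavitha~\cite{FK}, building on~\cite{GJW}, showed that an \emph{exact} formulation on a graph with $m$ edges may need size $2^{\Omega(m/\log m)}$. This does not exclude a small LP that beats $1/2$, or one that decides feasibility.

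There is a general obstacle here. Lower bounds for approximate formulations are known for linear programs~\cite{CLRS,KMR} and for semidefinite programs~\cite{LRS}, including the recent exponential bounds of OpenAI~\cite{OAI} and of Kothari and Lin~\cite{KL}. As far as we know, all of them need a gap that is bounded from below, because their proofs carry an additive error. An LP that only decides feasibility promises no gap. Such LPs were studied as a model of monotone computation by Oliveira and Pudl\'ak~\cite{OP} and by Hrube\v{s}~\cite{Hru}, who left open the problem of proving strong explicit lower bounds (see~\cite{Part} for recent related work). The model simulates monotone circuits. For those, the best explicit bound we know of is $2^{n^{1/2-o(1)}}$~\cite{CKR}, while bounds $2^{\Omega(n)}$ are known for monotone formulas and span programs~\cite{PR}.

\smallskip

\noindent{\bf Our contribution.} We determine, up to the constant in the exponent, the size of the LPs needed for all three problems of~\cite{FPZ}. For the maximum weight, the size jumps from $O(m)$ at the factor $1/2$ to $2^{\Theta(m)}$ at every larger factor. For the minimum weight and for feasibility it is $2^{\Theta(m)}$. In particular, the worst-case extension complexity of the popular matching polytope is $2^{\Theta(m)}$. The same argument gives explicit lower bounds $2^{\Omega(n)}$ for monotone linear programs and for monotone circuits.

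The proof has two parts. The first is a linear-size reduction. As in~\cite{FPZ}, a violated clause opens an alternating path from an exposed node to a blocking edge, but now one graph serves all instances and the weights select among them. The second part is the lifting theorem, which is our main technical contribution. We follow the approach of~\cite{CLRS,GLMWZ,KMR} and approximate the slacks of the LP by nonnegative combinations of short conjunctions. The new point is that the error can be made \emph{multiplicative}, at every point and for exponentially many slacks at once. A dimension count then removes the error altogether. Several earlier ideas enter these steps, and we credit them where they are used.

\smallskip

\noindent{\bf Organization of the paper.} Section~\ref{sec:results} states the problems and the results, and Section~\ref{sec:def} collects basic facts. The reduction is in Section~\ref{sec:red} and the lifting theorem is in Section~\ref{sec:lift}. The two are independent. We combine them in Section~\ref{sec:main} and derive the consequences in Section~\ref{sec:last}.

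\section{Problems and statement of main results}\label{sec:results}

A \emph{preference system} $(G,<)$ is a bipartite graph $G=(A\cup B,E)$ in which each node ranks its neighbors strictly. Every node prefers having a partner to having none. Let $\phi(M,M')$ count the nodes that prefer matching $M$ to matching $M'$. Then $M$ is \emph{popular} if $\phi(M,M')\geq\phi(M',M)$ for all $M'$. Let $P\subseteq\R^E$ be the convex hull of the incidence vectors of the popular matchings.

A polyhedron has \emph{size at most $r$} if it is an affine image of a polyhedron given by $r$ linear inequalities and any number of linear equations. A \emph{relaxation} is a polyhedron $K\supseteq P$. It may depend on $(G,<)$ in any way and may use arbitrary real coefficients. We consider the three problems of~\cite{FPZ} in this model.

\begin{problem}[Forbidden or forced edges -- \texttt{pmffe}]
{\bf Given:} $(G,<)$. {\bf Find:} a relaxation $K$ such that, for every $F\subseteq E$, if some $x\in K$ is $0$ (resp.\ $1$) on all of $F$, then some popular matching avoids (resp.\ contains) $F$.
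\end{problem}

\begin{problem}[Maximum weight -- \texttt{mwp}]
{\bf Given:} $(G,<)$ and $\rho\in(0,1]$. {\bf Find:} a relaxation $K$ with $\rho\cdot\sup_{x\in K}w^{T}x\leq\max_{x\in P}w^{T}x$ for all $w\geq0$.
\end{problem}

\begin{problem}[Minimum weight -- \texttt{miwp}]
{\bf Given:} $(G,<)$ and $\gamma\in[1,\infty)$. {\bf Find:} a relaxation $K$ with $\min_{x\in P}w^{T}x\leq\gamma\cdot\inf_{x\in K}w^{T}x$ for all $w\geq0$.
\end{problem}

\begin{theorem}\label{thm:main}
There is $c>0$ such that, for every large $m$, some preference system with at most $m$ edges has the following property. For every relaxation $K$ of size at most $2^{cm}$, there are nonempty $F^{in},F^{out}\subseteq E$ and $x\in K$ such that:
\begin{enumerate}[(i)]
\item $x$ is $1$ on $F^{in}$ and $0$ on $F^{out}$;
\item every popular matching contains at most half of $F^{in}$ and at least half of $F^{out}$.
\end{enumerate}
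\end{theorem}

This settles all three problems.

\begin{theorem}\label{thm:threshold}
On preference systems with at most $m$ edges, \texttt{mwp} with $\rho=1/2$ always has a solution of size $O(m)$. For large $m$, the worst-case size of a smallest solution lies between $2^{cm}$ and $2^m$ for each of the following: \texttt{mwp} with any $\rho>1/2$; \texttt{miwp} with any $\gamma$; and either version of \texttt{pmffe}. The constant $c>0$ is absolute, and $\rho$ and $\gamma$ may depend on $m$ arbitrarily.
\end{theorem}

Feasibility with forbidden edges is a monotone Boolean function. For $E'\subseteq E$, let $f_{\rm pop}(E')=1$ if some popular matching is contained in $E'$. We also consider a monotone function in P. Given a fixed list of equations over $\mathbb F_2$, let $f_\oplus(u)=1$ if the list is satisfiable after the subset $u$ is deleted. Call $K\subseteq\R^n$ \emph{up-closed} if $K+\R^n_+=K$.

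\begin{theorem}\label{thm:monotone}
There are $c>0$ and infinite families of preference systems and of lists of equations, constructible in polynomial time, for which the following holds. Let $f$ be $f_{\rm pop}$ or $f_\oplus$, and let $n$ be its number of variables.
\begin{enumerate}[(i)]
\item Every up-closed polyhedron that contains $f^{-1}(1)$ and avoids $f^{-1}(0)$ has size at least $2^{cn}$.
\item For every $\varepsilon\in(0,1]$, the matrix with entries $\sum_iu_i(1-v_i)-\varepsilon$, for $u\in f^{-1}(1)$ and $v\in f^{-1}(0)$, has nonnegative rank at least $2^{cn}$.
\item Every monotone circuit for $f$ has at least $2^{cn}$ gates.
\end{enumerate}
\end{theorem}

Part (i) is essentially the weak monotone LP model of~\cite{OP}, and part (ii) concerns the monotone $\varepsilon$-sensitive rank of~\cite{Hru}. The function $f_\oplus$ is the dual of a sparse version of the XOR-SAT function of~\cite{GKRS}, for which a monotone circuit bound $2^{n^{\Omega(1)}}$ is proved there.

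\section{Definitions and basic facts}\label{sec:def}

\subsection{Popular matchings}

Fix a matching $M$, and let $V(M)$ be the set of nodes it covers. On an edge $uv\notin M$, node $u$ \emph{votes} $+$ if it is exposed or prefers $v$ to its partner, and $-$ otherwise. Let $\wt_M(uv)$ be $2$ for a $(+,+)$ edge, $-2$ for a $(-,-)$ edge, and $0$ for all other edges, including those of $M$. For every matching $M'$,
\begin{equation}\label{eq:votes}
\phi(M',M)-\phi(M,M')=\sum_{e\in M'}\wt_M(e)-|V(M)\setminus V(M')|.
\end{equation}
The matching $M$ is \emph{stable} if no edge is $(+,+)$. We use one part of the characterization of Huang and Kavitha.

\begin{theorem}[\cite{HK}]\label{thm:HK}
If $M$ is popular, then no $M$-alternating path starts at an exposed node, contains a $(+,+)$ edge, and contains no $(-,-)$ edge.
\end{theorem}

The next two facts are standard. The vector in the second is the dual certificate that goes back to~\cite{KMN}.

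\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item If $S$ is stable and $M$ is popular, then $M$ covers $V(S)$ and contains no edge that is $(-,-)$ with respect to $S$.
\item Let $\alpha\in\{0,\pm1\}^{A\cup B}$ have sum $0$, vanish on the $M$-exposed nodes, and satisfy $\alpha_u+\alpha_v\geq\wt_M(uv)$ on all edges. Then $M$ is popular.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\phi(M,S)-\phi(S,M)\geq0$ as in~\eqref{eq:votes}. No term on the right is positive, so all terms vanish. (b) The right side of~\eqref{eq:votes} is at most $\sum_{v\in V(M')}\alpha_v+\sum_{v\notin V(M')}\alpha_v=0$.
\end{proof}

\subsection{Parity systems}

A \emph{parity system} on $z\in\{\pm1\}^N$ is a list of equations $\chi_S(z)=\beta$. Here $\chi_S(z)=\prod_{i\in S}z_i$, the \emph{scope} $S$ has three elements, and $\beta=\pm1$. A \emph{conjunction} $C$ fixes the values of some variables. Their number $|C|$ is its \emph{width}, and $\one_C$ is its indicator.

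A \emph{$d$-pseudo-solution} is a linear functional $\pE$ on the multilinear polynomials of degree at most $2d$, with the following property. For each set $I$ of at most $2d$ variables, $\pE$ acts on the functions of $z_I$ as the average over a nonempty set of assignments to $I$, each of which satisfies all equations with scope inside $I$. Call a conjunction $C$ \emph{null} if $|C|\leq d$ and $\pE\one_C=0$. Directly from the definition:
\begin{itemize}
\item[(P1)] if $|C|\leq d$ and $C$ is not null, then $\pE\one_C\geq2^{-|C|}$;
\item[(P2)] if $C$ is null and $|S|\leq d$, then $\pE[\one_C\chi_S]=0$;
\item[(P3)] a conjunction of width at most $d$ that falsifies an equation is null.
\end{itemize}
The following construction is due to Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}. We include the short proof.

\begin{lemma}\label{lem:systems}
There is $\delta\in(0,1)$ such that the following systems exist, each with a $d$-pseudo-solution for some $d\geq\delta N$.
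\begin{enumerate}[(a)]
\item For every large $N$, a system of $8N$ pairs of equations in which no assignment satisfies both equations of more than $4N$ pairs.
\item For infinitely many $N$, an unsatisfiable system of $O(N)$ equations, constructible in polynomial time.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $T$ of equations, let $\partial T$ be the set of variables that occur in an odd number of them. Suppose that $|\partial T|\geq\gamma|T|$ whenever $|T|\leq\kappa N$, for constants $\gamma,\kappa>0$. Put $d=\lfloor\gamma\kappa N/4\rfloor$. For $|S|\leq2d$, say that $T$ \emph{derives} $S$ if $\partial T=S$ and $|T|\leq\kappa N/2$. By expansion, there is at most one such $T$. Let $\pE\chi_S$ be the product of the right-hand sides in $T$, or $0$ if $S$ is not derivable.

Let $|I|\leq2d$, and let $T,T'$ derive $S,S'\subseteq I$. Then $|T\triangle T'|\leq2d/\gamma\leq\kappa N/2$, so $T\triangle T'$ derives $S\triangle S'$. Hence the derivable subsets of $I$ form a group on which $S\mapsto\pE\chi_S$ is a character. It follows that $\pE$ averages the functions of $z_I$ over the assignments with $\chi_S(z)=\pE\chi_S$ for all derivable $S\subseteq I$. Each equation derives its own scope, so $\pE$ is a $d$-pseudo-solution.

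(a) Choose the $16N$ scopes and right-hand sides independently and uniformly. An assignment satisfies each pair with probability $1/4$. By Hoeffding's inequality, it satisfies more than $4N$ pairs with probability at most $e^{-N}$, and we take a union bound over the $2^N$ assignments. The probability that some $s$ scopes cover at most $7s/4$ variables is at most
\[
\binom{16N}{s}\binom{N}{\lfloor7s/4\rfloor}\Big(\frac{7s}{4N}\Big)^{3s}\leq\big(O(1)\cdot(s/N)^{1/4}\big)^s .
\]
The sum over $1\leq s\leq\kappa N$ is below $1/2$ for small $\kappa$. If $s$ scopes cover more than $7s/4$ variables, then at least $s/2$ variables occur exactly once. So we can take $\gamma=1/2$.

(b) Take an explicit cubic expander~\cite{Mor}, with a variable for each edge and an equation for each vertex. Choose right-hand sides with product $-1$. The system is unsatisfiable, and $\partial T$ is the edge boundary of $T$.
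\end{proof}

\section{The reduction}\label{sec:red}

A \emph{constraint} is a Boolean function of at least one and at most six variables. This section proves the following lemma.

\begin{lemma}\label{lem:reduction}
Given constraints $(C_j)_{j\in J}$ on $q$ variables, one can build in polynomial time a preference system with $O(q+|J|)$ edges, among them distinct edges $e_j,\bar e_j,f_j,\bar f_j$ for $j\in J$, such that:
\begin{enumerate}[(a)]
\item every popular matching contains exactly one of $e_j,\bar e_j$ and exactly one of $f_j,\bar f_j$;
\item if a popular matching $M$ contains some $e_i$ and some $f_{i'}$, then one assignment satisfies every $C_j$ with $e_j\in M$ or $f_j\in M$;
\item every assignment $Y$ has a popular matching $M_Y$ that contains $e_j$ and $f_j$ when $Y$ satisfies $C_j$, and contains $\bar e_j$ and $\bar f_j$ otherwise.
\end{enumerate}
\end{lemma}

\subsection{From constraints to rules}

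For a side $X\in\{A,B\}$, let $\bar X$ be the other side. We use \emph{switches}, whose state is $A$ or $B$, and \emph{toggles}, which are \emph{on} or \emph{off}.

Create a \emph{main switch} for each of the $2q$ literals. A \emph{clause} $(X;v_1,\dots,v_k)$ consists of a side and $k\geq0$ main switches. It \emph{holds} if some $v_i$ is in state $X$. We write $\emptyset$ for the clause with side $A$ and $k=0$, which never holds. The \emph{clauses of $C_j$} are of two kinds:
\begin{itemize}
\item for each assignment to the variables of $C_j$ that violates $C_j$, the clause with side $A$ on the literals that this assignment makes false;
\item for each variable of $C_j$, the clause with side $B$ on its two literals.
\end{itemize}
An assignment $Y$ \emph{induces} state $A$ on its true literals and state $B$ on its false ones. If $Y$ satisfies $C_j$, then all clauses of $C_j$ hold. Conversely, any states \emph{define} an assignment, in which a variable is true exactly when its positive literal is in state $A$. If all clauses of $C_j$ hold, then this assignment satisfies $C_j$. Indeed, the clauses with side $B$ ensure that every literal of $C_j$ in state $A$ is true.

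Create toggles $H$ and $H'$, and toggles $L_j,R_j$ for $j\in J$. A \emph{rule} $(T,T',c)$ says: if $T$ is on and $T'$ is off, then the clause $c$ holds. For each $j\in J$ we take the rules
\[
(H,L_j,\emptyset),\qquad(R_j,H',\emptyset),\qquad\text{and}\qquad(H',L_j,c),\quad(R_j,H,c)\quad\text{for every clause $c$ of $C_j$.}
\]
The first two are called \emph{empty rules}. No toggle is the first entry of one empty rule and the second entry of another.

\subsection{The preference system}

Superscripts give the side of a node.

A toggle $T$ is a path $s_T^A,r_T^B,r_T^A,s_T^B$. It is off if its middle edge is matched, and on if its two outer edges are matched. Let $e_j$ be the middle edge of $L_j$ and $\bar e_j$ one of its outer edges. Let $\bar f_j$ be the middle edge of $R_j$ and $f_j$ one of its outer edges.

A switch $v$ is a $4$-cycle on the nodes $v^A,\tilde v^A,v^B,\tilde v^B$. State $A$ is the matching $\{v^Av^B,\tilde v^A\tilde v^B\}$, and state $B$ is the matching $\{v^A\tilde v^B,\tilde v^Av^B\}$.

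The edges so far are \emph{internal}. We add three kinds of \emph{external} edges.
\begin{itemize}
\item \emph{Hub edges} $v^Xr_H^{\bar X}$, for every main switch $v$ and both sides $X$.
\item For each rule $(T,T',(X;v_1,\dots,v_k))$, create new switches $u_1,\dots,u_k$, called \emph{copies}, and the \emph{chain edges}
\[
s_T^Xu_1^{\bar X},\qquad u_i^Xu_{i+1}^{\bar X}\quad(1\leq i<k),\qquad u_k^Xr_{T'}^{\bar X}.
\]
For $k=0$ there is the single chain edge $s_T^Xr_{T'}^{\bar X}$. The endpoint on side $X$ is the \emph{tail} and the other is the \emph{head}.
\item For the same rule, the \emph{consistency edges} $v_i^Xu_i^{\bar X}$ for $1\leq i\leq k$.
\end{itemize}
The preferences are listed from best to worst, with an arbitrary order inside each group.
\begin{itemize}
\item $r_T^X$: first $r_T^{\bar X}$; then $s_T^{\bar X}$; then its external edges.
\item $s_T^X$: its external edges; then $r_T^{\bar X}$.
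\item A switch node on side $X$: its hub edge; its partner in state $X$; its consistency edges and the chain edges of which it is the tail; its partner in state $\bar X$; the chain edges of which it is the head.
\end{itemize}
The graph is bipartite and has $O(q+|J|)$ edges. Suppose a matching uses only internal edges, sets every toggle on or off, and puts every switch in a state. Then the votes are as follows.
\begin{itemize}
\item[(V1)] Each unmatched internal edge of a switch gets one $+$ and one $-$.
\item[(V2)] On a chain edge, the head votes $-$. A tail $s_T^X$ votes $+$, and a tail $u_i^X$ votes $+$ exactly when $u_i$ is in state $\bar X$.
\item[(V3)] On a consistency edge $v_i^Xu_i^{\bar X}$, node $v_i^X$ votes $+$ exactly when $v_i$ is in state $\bar X$, and node $u_i^{\bar X}$ votes $+$ exactly when $u_i$ is in state $X$.
\item[(V4)] On a hub edge, the switch votes $+$ and the toggle votes $-$.
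\item[(V5)] The middle edge of a toggle that is on is $(+,+)$. The outer edges of a toggle that is off get one $+$ and one $-$.
\end{itemize}

\subsection{Properties of popular matchings}

\begin{claim}\label{cl:internal}
A popular matching $M$ uses no external edge, sets every toggle on or off, and puts every switch in a state.
\end{claim}

\begin{proof}
Let $S_X$ turn all toggles off and put all switches in state $X$. By (V1)--(V5), $S_X$ is stable. By Lemma~\ref{lem:basic}(a), $M$ covers all switch nodes and all nodes $r_T^A,r_T^B$.

Consider a copy $u$ in a rule with side $X$. The chain edge with tail $u^X$ is $(-,-)$ with respect to $S_X$, so it is not in $M$. Both nodes of $u$ on side $X$ are therefore matched inside $u$, and they use up the other two nodes. Thus no external edge at a copy is in $M$. Only hub edges and edges of empty rules remain.

Suppose $r_T^{\bar X}$ is matched by an external edge. Then $s_T^X$ is not exposed, since otherwise $s_T^Xr_T^{\bar X}$ is a $(+,+)$ edge at an exposed node, against Theorem~\ref{thm:HK}. So $s_T^X$ is matched as the tail of an empty rule. This is impossible if $T$ is the second entry of an empty rule. Hence $M$ contains no edge of an empty rule. By the same observation for $T=H$, it contains no hub edge either. The covering property gives the rest.
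\end{proof}

This proves Lemma~\ref{lem:reduction}(a).

\subsection{From popular matchings to assignments}

\begin{claim}\label{cl:rules}
A popular matching $M$ obeys all empty rules. If $H$ is off, then $M$ obeys all rules.
\end{claim}

\begin{proof}
By (V1), in either state a switch $v$ has an alternating path between $v^A$ and $v^B$ that begins and ends with edges of $M$ and has no $(-,-)$ edge. We denote it by $\leadsto$.

Let $(T,T',(X;v_1,\dots,v_k))$ be a rule with $T$ on and $T'$ off. Suppose no copy $u_i$ is in state $X$. Then
\[
s_{T'}^{\bar X},\ r_{T'}^X,\ r_{T'}^{\bar X},\ u_k^X\leadsto u_k^{\bar X},\ \dots,\ u_1^X\leadsto u_1^{\bar X},\ s_T^X,\ r_T^{\bar X},\ r_T^X
\]
is an alternating path from an exposed node. By (V2) and (V5), it has no $(-,-)$ edge and ends with a $(+,+)$ edge. This contradicts Theorem~\ref{thm:HK}. The case $k=0$ is included, so all empty rules are obeyed.

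So some $u_i$ is in state $X$. Suppose $H$ is off and $v_i$ is in state $\bar X$. By (V3)--(V5), the path
\[
s_H^X,\ r_H^{\bar X},\ r_H^X,\ v_i^{\bar X}\leadsto v_i^X,\ u_i^{\bar X}
\]
gives the same contradiction. Hence $v_i$ is in state $X$.
\end{proof}

Now let $M$ contain $e_i$ and $f_{i'}$, so that $L_i$ is off and $R_{i'}$ is on. By the empty rules, $H$ is off and $H'$ is on. Hence all rules are obeyed. If $e_j\in M$ or $f_j\in M$, then all clauses of $C_j$ hold, and the assignment defined by the main switches satisfies $C_j$. This proves Lemma~\ref{lem:reduction}(b).

\subsection{From assignments to popular matchings}

Given $Y$, define $M_Y$ as follows. Turn $H$ off and $H'$ on. If $Y$ satisfies $C_j$, turn $L_j$ off and $R_j$ on. Otherwise turn $L_j$ on and $R_j$ off. Give the main switches the states induced by $Y$, and give each copy $u_i$ the state of $v_i$. All rules are obeyed.

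We exhibit a vector $\alpha$ for Lemma~\ref{lem:basic}(b). On a toggle that is on, let $\alpha$ be $1$ at the two $r$-nodes and $-1$ at the two $s$-nodes. For a rule $(T,T',(X;v_1,\dots,v_k))$, define an index $i^*$:
\begin{itemize}
\item $i^*=0$ if $T$ is off;
\item $i^*=k$ if $T$ and $T'$ are on;
\item otherwise $i^*$ is the first index with $v_{i^*}$ in state $X$.
\end{itemize}
On the copies $u_i$ with $i\leq i^*$, let $\alpha$ be $-1$ on side $X$ and $1$ on side $\bar X$. Let $\alpha$ be $0$ at all other nodes. Then $\alpha$ has sum $0$ and vanishes on the exposed nodes.

The edge inequalities hold with equality on internal edges. Hub edges and consistency edges have weight $0$, and $\alpha\geq0$ at their endpoints. A chain edge has weight at most $0$. The values of $\alpha$ at its endpoints have a nonnegative sum, except on the edge with tail $u_{i^*}^X$ when $T$ is on and $T'$ is off. There the sum is $-1$ and the edge is $(-,-)$. So $M_Y$ is popular, and Lemma~\ref{lem:reduction} is proved. \hfill$\square$

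\section{The lifting theorem}\label{sec:lift}

Replace each variable $z_i$ by a block of $\ell$ bits. For $Y\in(\{\pm1\}^\ell)^N$ and a \emph{pointer} $p\in[\ell]^N$, let $Y_p=(Y_{i,p_i})_{i\in[N]}$.

\begin{theorem}\label{thm:lift}
For every $\delta\in(0,1)$ there is an integer $\ell$ such that the following holds for all $N\geq2$. Let $\pE$ be a $d$-pseudo-solution on $N$ variables with $d\geq\delta N$. Let $g_1,\dots,g_r$ be nonnegative functions on $(\{\pm1\}^\ell)^N$, with $r\leq2^N$. Then there are a pointer $p$ and real numbers $\mu(Y)$ such that
\[
\sum_Y\mu(Y)=1,\qquad\sum_Y\mu(Y)g_j(Y)\geq0\ \text{ for all }j,\qquad\sum_Y\mu(Y)\one_C(Y_p)=0\ \text{ for all null }C.
\]
\end{theorem}

The numbers $\mu(Y)$ may be negative. No bound is assumed on the values of the $g_j$.

In the next three subsections, $\Omega=(\{\pm1\}^b)^t$ and $W\in[b]^t$ is a pointer. Expectations, probabilities, and norms refer to uniform distributions. The \emph{fiber} of $y\in\{\pm1\}^t$ is $\{Y\in\Omega:Y_W=y\}$, which has measure $2^{-t}$. For $f:\Omega\to\R$, let $f_W(y)=\E[f\mid Y_W=y]$. A \emph{conical junta of width $k$} is a nonnegative combination of indicators of conjunctions of width at most $k$.

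\subsection{An additive approximation}

We begin with an additive estimate, which we do not claim as a main contribution. Results of this kind appear in~\cite{GLMWZ,KMR} for gadgets of growing size. The proof handles one block at a time with a potential, as does the theorem on sums of squares in~\cite{OAI}.

\begin{lemma}\label{lem:additive}
Let $g:\Omega\to\R_+$ and $\lambda=\sqrt b/4$. For each $W$ one can write $g_W=\sum_Cw_C(W)\one_C$ with $w_C(W)\geq0$, in such a way that
\[
\E_W\sum_C\lambda^{|C|}w_C(W)\leq2^t\|g\|_2 .
\]
\end{lemma}

\begin{proof}
We use induction on $t$. The case $t=0$ is trivial. Let $\bar g$ and $\hat g_k$ be the averages of $g$ and of $g\cdot Y_{t,k}$ over the last block. They are functions of the other blocks, and $|\hat g_k|\leq\bar g$. Define the nonnegative functions
\[
g_{k,*}=\bar g-|\hat g_k|,\qquad g_{k,\sigma}=|\hat g_k|+\sigma\hat g_k\quad(\sigma=\pm1).
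\]
The average of $g$ over the last block, given $Y_{t,k}=\sigma$, is $\bar g+\sigma\hat g_k=g_{k,*}+g_{k,\sigma}$. For $W_t=k$, apply the induction hypothesis to these three functions, and append the condition $y_t=\sigma$ to each conjunction that comes from $g_{k,\sigma}$. Bessel's inequality gives $\sum_k\|\hat g_k\|_2^2\leq\|g\|_2^2$. Therefore
\[
\E_k\big[\|g_{k,*}\|_2+\lambda\|g_{k,1}\|_2+\lambda\|g_{k,-1}\|_2\big]\leq\Big(1+\frac{4\lambda}{\sqrt b}\Big)\|g\|_2=2\|g\|_2 .\qedhere
\]
\end{proof}

\subsection{Reweighting}

Lemma~\ref{lem:additive} says nothing about fibers on which $g$ is far smaller than its norm. To deal with them, we lower the weight of a few points so that no point matters too much to its own fibers. The choice of weights is in the spirit of Forster's rescaling~\cite{For}. For $f>0$, put
\[
\varrho_f(W,Y)=\frac{f(Y)}{f_W(Y_W)} .
\]
For each $W$, this function has mean $1$ on every fiber.

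\begin{lemma}\label{lem:weights}
Let $g_1,\dots,g_r:\Omega\to(0,\infty)$ and $\Lambda>r$. There is $\omega:\Omega\to(0,1]$ with $\Pr[\omega<1]\leq r/\Lambda$ such that $\E_W\varrho_{\omega g_j}(W,Y)\leq\Lambda$ for all $j$ and all $Y$.
\end{lemma}

\begin{proof}
For $u:\Omega\to(-\infty,0]$, let
\[
\Psi(u)=\sum_j\E_{W,y}\log\,(e^ug_j)_W(y)-\Lambda\,\E u .
\]
By Jensen's inequality, $\Psi(u)\geq(\Lambda-r)\,\E|u|+\sum_j\log\min g_j$. So $\Psi$ has a minimizer $u$. Let $\omega=e^u$. The partial derivative of $\Psi$ in $u(Y)$ is $(\pi(Y)-\Lambda)/|\Omega|$, where
\[
\pi(Y)=\sum_j\E_W\varrho_{\omega g_j}(W,Y).
\]
By optimality, $\pi\leq\Lambda$ everywhere, with equality wherever $u<0$. Since $\E\pi=r$, we get $\Lambda\Pr[\omega<1]\leq r$.
\end{proof}

The lemma bounds $\varrho_f$ on average over $W$. A point could still have $\varrho_f$ as large as $\Lambda b^t$ for one special pointer, and each fiber could be dominated by such points. The next lemma rules this out. Its symmetrization is inspired by the fragment arguments for spread families~\cite{ALWZ,PP}. We use Bonami's inequality~\cite[Chapter~9]{OD}: for a real function $h$ on a Boolean cube and $0\leq\tau\leq1$,
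\[
\sum_S\tau^{|S|}\hat h(S)^2\leq\|h\|_{1+\tau}^2 .
\]

\begin{lemma}\label{lem:spread}
For every $\theta\in(0,1]$, the following holds for all large enough $b$ and all $t\geq1$. Let $f>0$ and $\varrho=\varrho_f$, and suppose $\E_W\varrho(W,Y)\leq16^t$ for all $Y$. Then
\[
\E_{W,Y}\big[\varrho\cdot\one\{\varrho>b^{\theta t}\}\big]\leq16^{-t}.
\]
\end{lemma}

\begin{proof}
Fix an integer $L$ with $L^{\theta/2}\geq2^{14}$. Take $b\geq L$ so large that $b^{\theta/2}\geq2^{17}$ and $(16b)^{2L/b}\leq2$. Put $\beta=2^{-11t}$.

Draw $Y$ and pointers $W^0,\dots,W^L$ independently and uniformly. For $\sigma\in\{0,\dots,L\}^t$, let $W^{[\sigma]}$ be the pointer with entries $W_i^{\sigma_i}$, and let $a(\sigma)=f_{W^{[\sigma]}}(Y_{W^{[\sigma]}})$. Let $\mathcal T$ be the event that at most a fraction $\beta$ of all $\sigma$ satisfy $a(\sigma)\leq a(0)$.

\emph{Step 1: $\Pr[\mathcal T]\leq\beta$.} In any list of numbers, at most a fraction $\beta$ of the entries are at least as large as at most a fraction $\beta$ of the entries. Cyclically permuting $W_i^0,\dots,W_i^L$, separately for each $i$, preserves the distribution and acts transitively on the indices $\sigma$. The bound follows.

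\emph{Step 2: $\E[\varrho(W^0,Y)\one_{\mathcal T}]\leq2^{-5t}$.} The event $\mathcal T$ is determined by the $L+1$ pointers and the bits they select. Let $\tilde\varrho$ be the conditional expectation of $\varrho(W^0,Y)$ given these data.

Fix $W^0$ and $Y_{W^0}$, and view $\varrho(W^0,\cdot)$ as a function $h$ of the remaining bits. It has mean $1$, and it is at most $(16b)^t$ by hypothesis. A set $S$ of remaining positions is entirely selected by $W^1,\dots,W^L$ with probability at most $\tau^{|S|}$, where $\tau=L/b$. Hence the conditional mean of $\tilde\varrho^2$ is at most
\[
\sum_S\tau^{|S|}\hat h(S)^2\leq\|h\|_{1+\tau}^2\leq(16b)^{2\tau t}\leq2^t .
\]
By Cauchy--Schwarz and Step 1, $\E[\varrho(W^0,Y)\one_{\mathcal T}]=\E[\tilde\varrho\,\one_{\mathcal T}]\leq2^{t/2}\sqrt\beta=2^{-5t}$.

\emph{Step 3: if $\varrho(W^0,Y)>b^{\theta t}$, then $\Pr[\mathcal T\mid W^0,Y]\geq1/2$.} Fix such $W^0$ and $Y$. If $a(\sigma)\leq a(0)$, then $\varrho(W^{[\sigma]},Y)>b^{\theta t}$. By Markov's inequality, at most a fraction $16^tb^{-\theta t}$ of all pointers have this property.

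If $\sigma$ has fewer than $\theta t/2$ zeros, then $W^{[\sigma]}$ is uniform on more than $t-\theta t/2$ of the blocks. So $a(\sigma)\leq a(0)$ has probability at most $b^{\theta t/2}\cdot16^tb^{-\theta t}\leq2^{-13t}$. The fraction of $\sigma$ with at least $\theta t/2$ zeros is at most $2^tL^{-\theta t/2}\leq2^{-13t}$. Thus the expected fraction of $\sigma$ with $a(\sigma)\leq a(0)$ is at most $2\cdot2^{-13t}\leq\beta/2$. Markov's inequality proves the step.

By Steps 2 and 3, the quantity in the lemma is at most $2\cdot2^{-5t}\leq16^{-t}$.
\end{proof}

\subsection{A multiplicative approximation}

\begin{lemma}\label{lem:mult}
For every $\varepsilon\in(0,1]$ there is $b$ such that the following holds for all $t\geq5$. Let $g_1,\dots,g_r:\Omega\to(0,\infty)$ with $r\leq2^t$. Then there are a pointer $W$, a probability distribution $\nu_y$ on each fiber, and conical juntas $Q_1,\dots,Q_r$ of width $\varepsilon t$ such that
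\[
Q_j(y)\leq\E_{\nu_y}[g_j]\leq(1+2^{-t})\,Q_j(y)\qquad\text{for all $j$ and all $y\in\{\pm1\}^t$.}
\]
\end{lemma}

\begin{proof}
Let $\theta=\varepsilon/10$. Take $b$ as in Lemma~\ref{lem:spread}, with $b^\theta\geq256$. Let $\omega$ be given by Lemma~\ref{lem:weights} with $\Lambda=16^t$, and put $f_j=\omega g_j$. These functions do not depend on $W$.

Let $\eta$ be the power of $2$ with $b^{-2\theta t}/2<\eta\leq b^{-2\theta t}$. Order $\Omega$ by decreasing value of $f_j$. For $0\leq i\leq1/\eta$, let $S_{j,i}$ be the initial segment of measure $i\eta$. Apply Lemma~\ref{lem:additive} to the indicator of $S_{j,i}$, and let $Q_{j,i}$ be the sum of the terms of width at most $\varepsilon t$. Note that $Q_{j,0}=0$. We claim that some $W$ satisfies, for all $j$, $i$, and $y$,
\begin{align}
0\leq\Pr[S_{j,i}\mid Y_W=y]-Q_{j,i}(y)&\leq\eta,\label{eq:tail}\\
\E\big[\varrho_{f_j}\one\{\varrho_{f_j}>b^{\theta t}\}\ \big|\ Y_W=y\big]&\leq2^{-t-3}.\label{eq:heavy}
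\end{align}

For a random $W$, the terms dropped from one set have expected total weight at most $2^t\lambda^{-\varepsilon t}\leq8^tb^{-5\theta t}$. There are at most $2^t/\eta$ nonempty sets. So~\eqref{eq:tail} fails with probability at most
\[
16^tb^{-5\theta t}/\eta^2\leq4\cdot16^tb^{-\theta t}\leq1/4 .
\]
By Lemma~\ref{lem:spread}, the left side of~\eqref{eq:heavy}, summed over all $j$ and $y$, has expectation at most $4^t\cdot16^{-t}$. So~\eqref{eq:heavy} fails with probability at most $2^{3-t}\leq1/4$. This proves the claim. Fix such a $W$.

For $u\geq0$, the level set $\{f_j>u\}$ is an initial segment. Let $S_{j,i(u)}$ be the largest of our segments inside it. The difference of the two sets has measure less than $\eta$, and hence relative measure less than $2^t\eta$ in each fiber. Define
\[
Q_j=\int_0^\infty Q_{j,i(u)}\,du .
\]
This is a conical junta of width $\varepsilon t$. By~\eqref{eq:tail},
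\begin{equation}\label{eq:level}
0\leq\Pr[f_j>u\mid Y_W=y]-Q_{j,i(u)}(y)\leq(2^t+1)\eta\qquad\text{for all }u\geq0 .
\end{equation}
Fix $y$, and let $F=(f_j)_W(y)=\int_0^\infty\Pr[f_j>u\mid Y_W=y]\,du$. Then $Q_j(y)\leq F$. To bound the difference, use~\eqref{eq:level} for $u\leq b^{\theta t}F$ and~\eqref{eq:heavy} for larger $u$:
\[
F-Q_j(y)\leq b^{\theta t}F\cdot(2^t+1)\eta+\E\big[f_j\one\{f_j>b^{\theta t}F\}\mid Y_W=y\big]\leq2^{-t-3}F+2^{-t-3}F .
\]

Finally, let $\nu_y$ be proportional to $\omega$ on the fiber of $y$, so that $\E_{\nu_y}[g_j]=F/\omega_W(y)$. Since $\Pr[\omega<1]\leq8^{-t}$, we have $1-4^{-t}\leq\omega_W(y)\leq1$. The lemma follows from $(1-2^{-t-2})(1-4^{-t})(1+2^{-t})\geq1$.
\end{proof}

\subsection{Removing the error}

A conjunction that is not null has enough positive mass to absorb a small multiplicative error. A null conjunction has none, so its error must be cancelled exactly. We do this with a second pointer and a dimension count. The count is a dual form of Razborov's rank method~\cite{Raz}, as applied to lifted problems by Pitassi and Robere~\cite{PR}.

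\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We may assume that all $g_j$ are positive. Indeed, apply the positive case to the functions $g_j+\tau$, with $\tau>0$. Some pointer $p$ works for arbitrarily small $\tau$. For this $p$, the feasible pairs $(\mu,\tau)$ form a polyhedron. Its projection to $\tau$ is closed, so $\tau=0$ is feasible.

Let $a=\lceil2^{10/\delta}\rceil$. Choose $\varepsilon>0$ with $\varepsilon a\leq\delta$ and $(2e/\varepsilon)^{\varepsilon a}\leq2$. Let $b$ be given by Lemma~\ref{lem:mult}, and put $\ell=ab$ and $t=aN$. Split each of the $N$ blocks into $a$ blocks of $b$ bits, and apply Lemma~\ref{lem:mult}. We obtain $W$, the distributions $\nu_y$, and the juntas $Q_j$, with
\[
\E_{\nu_y}[g_j]=h_j(y)\,Q_j(y),\qquad1\leq h_j\leq1+2^{-t}\leq1+2^{-3N}.
\]
We now view $y$ as an element of $(\{\pm1\}^a)^N$. Let $\mathcal C$ be the set of conjunctions on $y$ of width at most $\varepsilon t$. We have $\varepsilon t\leq\delta N\leq d$ and $|\mathcal C|\leq(2e/\varepsilon)^{\varepsilon t}\leq2^N$.

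\emph{Choosing the second pointer.} Let $\mathcal H$ consist of the constant $1$ and the functions $h_j\one_C$ with $C\in\mathcal C$. Then $|\mathcal H|\leq8^N$. Let $\mathcal V$ be the span of all products
\[
h(y)\prod_{i\in S}y_{i,k_i},\qquad h\in\mathcal H,\quad S\subseteq[N],\quad|S|<N-d,\quad k_i\in[a].
\]
Then $\dim\mathcal V\leq16^Na^{N-d}\leq2^{-6N}a^N$. Let $\Pi$ be the orthogonal projection onto $\mathcal V$.

For $\xi\in[a]^N$, let $\psi_\xi(y)=\prod_{i\in[N]}y_{i,\xi_i}$. These $a^N$ functions are orthonormal, so $\sum_\xi\|\Pi\psi_\xi\|_2^2\leq\dim\mathcal V$. Fix $\xi$ with $\|\Pi\psi_\xi\|_2\leq2^{-3N}$.

\emph{The corrected functional.} Let $D(z)=\sum_{|S|\leq2d}(\pE\chi_S)\chi_S(z)$. Then $\|D\|_2\leq2^{N/2}$, and $\E[Dg]=\pE g$ for every $g$ of degree at most $2d$. Define
\[
\Delta=(\psi_\xi-\Pi\psi_\xi)\cdot\psi_\xi\cdot D(y_\xi).
\]
Since $\psi_\xi^2=1$, Cauchy--Schwarz gives
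\begin{equation}\label{eq:close}
\|\Delta-D(y_\xi)\|_1\leq\|\Pi\psi_\xi\|_2\,\|D\|_2\leq2^{-5N/2}.
\end{equation}
In particular $\E\Delta>0$, because $\E D=1$.

Let $C$ be null. By (P2), $D\one_C$ has no Fourier coefficient of degree at most $d$. So $\chi_{[N]}D\one_C$ has degree less than $N-d$, and $\psi_\xi\,D(y_\xi)\one_C(y_\xi)\,h\in\mathcal V$ for every $h\in\mathcal H$. As $\psi_\xi-\Pi\psi_\xi$ is orthogonal to $\mathcal V$,
\begin{equation}\label{eq:zero}
\E\big[\Delta\cdot\one_C(y_\xi)\cdot h\big]=0\qquad\text{for all null $C$ and all $h\in\mathcal H$.}
\end{equation}

\emph{Positivity.} We show that $\E[\Delta h_j\one_C]\geq0$ for all $j$ and all $C\in\mathcal C$. Write $\one_C(y)=\one_{C'}(y_\xi)\one_{C''}(y)$, where $C''$ involves only positions that $\xi$ does not select. If $C'$ is null, then the expectation is $0$ by~\eqref{eq:zero}, with $h=h_j\one_{C''}$. Otherwise (P1) gives
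\[
\E[D(y_\xi)\one_C]=2^{-|C''|}\,\pE\one_{C'}\geq2^{-|C|}\geq2^{-N}.
\]
Inserting the factor $h_j$ changes this by at most $2^{-3N}\|D\|_2\leq2^{-5N/2}$. Replacing $D(y_\xi)$ by $\Delta$ then changes it by at most $2\cdot2^{-5N/2}$, by~\eqref{eq:close}. The result is positive for $N\geq2$. Summing over the terms of $Q_j$ gives $\E[\Delta h_jQ_j]\geq0$.

\emph{Conclusion.} Let $p$ be the pointer with $Y_p=(Y_W)_\xi$, and put
\[
\mu(Y)=\frac{2^{-t}\,\Delta(Y_W)\,\nu_{Y_W}(Y)}{\E\Delta}.
\]
For every $g$, we have $\sum_Y\mu(Y)g(Y)=\E_y\big[\Delta(y)\,\E_{\nu_y}[g]\big]/\E\Delta$. This equals $1$ for $g=1$, and it is nonnegative for $g=g_j$. For $g=\one_C(Y_p)$ with $C$ null, it is $0$ by~\eqref{eq:zero} with $h=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We first restate Theorem~\ref{thm:lift} for polyhedra.

\begin{corollary}\label{cor:poly}
In the setting of Theorem~\ref{thm:lift}, let $K$ be a polyhedron of size at most $2^N$ that contains a point $u_Y$ for each $Y$. Then there are $p$ and $\mu$ with $\sum_Y\mu(Y)=1$ and $\sum_Y\mu(Y)u_Y\in K$, such that $\sum_Y\mu(Y)\one_C(Y_p)=0$ for all null $C$.
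\end{corollary}

\begin{proof}
Write $K$ as an affine image of a polyhedron $Q$ with at most $2^N$ inequalities. Choose a preimage $\hat u_Y\in Q$ of each $u_Y$, and let $g_j(Y)$ be its slack in the $j$-th inequality. Take $p$ and $\mu$ from Theorem~\ref{thm:lift}. The affine combination $\sum_Y\mu(Y)\hat u_Y$ satisfies the equations of $Q$ and has nonnegative slacks. So it lies in $Q$, and its image lies in $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the system of Lemma~\ref{lem:systems}(a), with $N$ so large that $d\geq6$. Let $\ell$ be the constant of Theorem~\ref{thm:lift}. We define constraints on the $\ell N$ variables $Y_{i,k}$. For each of the $8N$ pairs, and each choice of an index $k_i\in[\ell]$ for every variable $z_i$ of the pair, create a constraint. It says that both equations hold when each $z_i$ is replaced by $Y_{i,k_i}$.

There are at most $8\ell^6N$ constraints, so Lemma~\ref{lem:reduction} gives a preference system with $O(N)$ edges. Given $m$, we can therefore choose $N\geq cm$, for an absolute constant $c>0$, so that there are at most $m$ edges.

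For a pointer $p$, let $J_p$ index the $8N$ constraints with $k_i=p_i$ for all their variables. Put
\[
F_p^{in}=\{e_j,f_j:j\in J_p\},\qquad F_p^{out}=\{\bar e_j,\bar f_j:j\in J_p\}.
\]
Each set has $16N$ edges. Let $M$ be popular. If $M$ contains no $e_j$ with $j\in J_p$, or no $f_j$ with $j\in J_p$, then $|M\cap F_p^{in}|\leq8N$. Otherwise Lemma~\ref{lem:reduction}(b) applies. No assignment satisfies more than $4N$ of the constraints in $J_p$, so again $|M\cap F_p^{in}|\leq8N$. By Lemma~\ref{lem:reduction}(a), $|M\cap F_p^{out}|\geq8N$. Thus (ii) holds for every $p$.

Let $K$ be a relaxation of size at most $2^{cm}\leq2^N$. Apply Corollary~\ref{cor:poly} to the incidence vectors $u_Y$ of the matchings $M_Y$. We obtain $p$, $\mu$, and the point $x=\sum_Y\mu(Y)u_Y\in K$. For $j\in J_p$, Lemma~\ref{lem:reduction}(c) gives
\[
u_Y(\bar e_j)=u_Y(\bar f_j)=1-u_Y(e_j)=1-u_Y(f_j)=\one\{Y_p\text{ violates the pair of }j\}.
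\]
By (P3), the right side is a sum of indicators $\one_C(Y_p)$ of null conjunctions. Hence $x$ is $0$ on $F_p^{out}$ and $1$ on $F_p^{in}$.
\end{proof}

\section{Consequences}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Take the preference system of Theorem~\ref{thm:main} and a relaxation $K$ of size at most $2^{cm}$. The sets $F^{in}$ and $F^{out}$ show that $K$ solves neither version of \texttt{pmffe}. With unit weights on $F^{in}$ and zero weights elsewhere, the supremum over $K$ is at least $|F^{in}|$, while the maximum over $P$ is at most $|F^{in}|/2$. So no $\rho>1/2$ is achieved. With unit weights on $F^{out}$, the infimum over $K$ is at most $0$, while the minimum over $P$ is positive. So no $\gamma$ is achieved.

The polytope $P$ itself solves all three problems. It has at most $2^m$ vertices, and hence size at most $2^m$.

For $\rho=1/2$ we put the algorithm of~\cite{FPZ} in polyhedral form. Cseh and Kavitha~\cite{CK} proved that every popular matching is contained in the union of a stable matching and a dominant matching. The convex hulls $P_s$ and $P_d$ of these two classes lie in $P$ and have size $O(m)$~\cite{Rot,CK,FK}. So
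\[
K=\{x:\ 0\leq x\leq x'+x''\text{ for some }x'\in P_s,\ x''\in P_d\}
\]
is a relaxation of size $O(m)$. For $w\geq0$, its maximum is at most twice the maximum over $P$.
\end{proof}

The system in Lemma~\ref{lem:systems}(a) is random. Without the factor $1/2$, we can use the explicit system instead.

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Repeat the construction of Section~\ref{sec:main} with the system of Lemma~\ref{lem:systems}(b), using single equations in place of pairs. This gives a list of $O(N)$ parity equations in the variables $Y_{i,k}$, which defines $f_\oplus$. It also gives a preference system with $O(N)$ edges, which defines $f_{\rm pop}$. In both cases $n=O(N)$. We identify sets with their incidence vectors.

For $f_\oplus$, let $u_Y$ be the set of equations violated by $Y$, and let $v_p$ be the complement of $J_p$. For $f_{\rm pop}$, let $u_Y=M_Y$, and let $v_p$ be the complement of $F_p^{out}$. Then $f(u_Y)=1$. The constraints in $J_p$ cannot all be satisfied, so $f(v_p)=0$. For $f_{\rm pop}$ this uses Lemma~\ref{lem:reduction}(a) and (b). Moreover, whenever $v_p(i)=0$, the function $Y\mapsto u_Y(i)$ is a sum of indicators $\one_C(Y_p)$ of null conjunctions.

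(i) Let $K$ be up-closed, contain $f^{-1}(1)$, and have size at most $2^N-2n$. Apply Corollary~\ref{cor:poly} to $K\cap[0,1]^n$. We obtain a pointer $p$ and a point $x\in K\cap[0,1]^n$ that vanishes wherever $v_p$ does. So $x\leq v_p$, and hence $v_p\in K$.

(ii) Suppose that $\sum_iu_i(1-v_i)-\varepsilon=\sum_{j=1}^ra_j(v)g_j(u)$, with $a_j,g_j\geq0$ and $r\leq2^N$. Apply Theorem~\ref{thm:lift} to the functions $Y\mapsto g_j(u_Y)$. Set $u=u_Y$ and $v=v_p$, multiply by $\mu(Y)$, and sum over $Y$. The left side becomes $-\varepsilon$, while the right side is nonnegative. This is a contradiction.

(iii) We use the standard simulation of a circuit by an LP (see~\cite{OP,Hru}). Take a circuit for $f$ with $s$ AND and OR gates of fan-in two. Introduce a variable $w_g$ for each input and each gate, with the constraints:
\begin{itemize}
\item $w_g\leq x_i$ if $g$ is the $i$-th input;
\item $w_g\leq w_h$ and $w_g\leq w_{h'}$ if $g=h\wedge h'$;
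\item $w_g\leq w_h+w_{h'}$ if $g=h\vee h'$;
\item $w_g\geq1$ if $g$ is the output.
\end{itemize}
The projection to $x$ is up-closed, contains $f^{-1}(1)$, and has size at most $2s+n+1$. For Boolean $x$, induction shows that $w_g>0$ only if $g$ evaluates to $1$. So the projection avoids $f^{-1}(0)$, and (i) applies.
\end{proof}

We close with two limitations. The constant $c$ that our proof gives is extremely small. Also, Lemma~\ref{lem:mult} uses the order on the values of a scalar slack, and we do not know whether Theorem~\ref{thm:main} holds for semidefinite relaxations.

\begin{thebibliography}{99}\small
\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194, 2021.
\bibitem{CKR} B.~P.~Cavalar, M.~Kumar, and B.~Rossman. Monotone circuit lower bounds from robust sunflowers. \emph{Algorithmica} 84, 2022.
\bibitem{CLRS} S.~O.~Chan, J.~R.~Lee, P.~Raghavendra, and D.~Steurer. Approximate constraint satisfaction requires large LP relaxations. \emph{J. ACM} 63, 2016.
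\bibitem{CK} \'A.~Cseh and T.~Kavitha. Popular edges and dominant matchings. \emph{Math. Program.} 172, 2018.
\bibitem{FK} Y.~Faenza and T.~Kavitha. Quasi-popular matchings, optimality, and extended formulations. arXiv:1904.05974.
\bibitem{FKPZ} Y.~Faenza, T.~Kavitha, V.~Powers, and X.~Zhang. Popular matchings and limits to tractability. \emph{SODA}, 2019.
\bibitem{FPZ} Y.~Faenza, V.~Powers, and X.~Zhang. Two-sided popular matchings in bipartite graphs with forbidden/forced elements and weights. arXiv:1803.01478.
\bibitem{For} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. Syst. Sci.} 65, 2002.
\bibitem{GS} D.~Gale and L.~S.~Shapley. College admissions and the stability of marriage. \emph{Amer. Math. Monthly} 69, 1962.
\bibitem{Gar} P.~G\"ardenfors. Match making: assignments based on bilateral preferences. \emph{Behavioral Science} 20, 1975.
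\bibitem{GJW} M.~G\"o\"os, R.~Jain, and T.~Watson. Extension complexity of independent set polytopes. \emph{SIAM J. Comput.} 47, 2018.
\bibitem{GKRS} M.~G\"o\"os, P.~Kamath, R.~Robere, and D.~Sokolov. Adventures in monotone complexity and TFNP. \emph{ITCS}, 2019.
\bibitem{GLMWZ} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J. Comput.} 45, 2016.
\bibitem{Gri} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret. Comput. Sci.} 259, 2001.
\bibitem{Hru} P.~Hrube\v{s}. On $\epsilon$-sensitive monotone computations. \emph{Comput. Complexity} 29, 2020.
\bibitem{HK} C.-C.~Huang and T.~Kavitha. Popular matchings in the stable marriage problem. \emph{Inform. and Comput.} 222, 2013.
\bibitem{KMN} T.~Kavitha, J.~Mestre, and M.~Nasre. Popular mixed matchings. \emph{Theoret. Comput. Sci.} 412, 2011.
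\bibitem{KL} P.~K.~Kothari and A.~D.~Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300.
\bibitem{KMR} P.~K.~Kothari, R.~Meka, and P.~Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC}, 2017.
\bibitem{LRS} J.~R.~Lee, P.~Raghavendra, and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{STOC}, 2015.
\bibitem{Mor} M.~Morgenstern. Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$. \emph{J. Combin. Theory Ser. B} 62, 1994.
\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{OP} M.~de~Oliveira Oliveira and P.~Pudl\'ak. Representations of monotone Boolean functions by linear programs. \emph{ACM Trans. Comput. Theory} 11, 2019.
\bibitem{OAI} OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, \texttt{github.com/openai/math}, 2026.
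\bibitem{PP} J.~Park and H.~T.~Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.} 37, 2024.
\bibitem{Part} F.~Part. Nonnegative rank bounds for the algebraic monotone calculus. arXiv:2611.01055.
\bibitem{PR} T.~Pitassi and R.~Robere. Strongly exponential lower bounds for monotone computation. \emph{STOC}, 2017.
\bibitem{Raz} A.~A.~Razborov. Applications of matrix methods to the theory of lower bounds in computational complexity. \emph{Combinatorica} 10, 1990.
\bibitem{Rot} U.~G.~Rothblum. Characterization of stable matchings as extreme points of a polytope. \emph{Math. Program.} 54, 1992.
\bibitem{Sch} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.
\end{thebibliography}

\end{document}
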